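\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ot}{\otimes}
\newcommand{\tq}{\widetilde{q}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\W}{\mc{W}}
\newcommand{\N}{\mc{N}}
\newcommand{\HC}{\mc{HC}}
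\newcommand{\tr}{\mf{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\gl}{\mathrm{gl}}

\begin{document}
\title[Quantum affine Howe duality]{Quantum affine Howe duality and Harish-Chandra modules over quantum real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Howe dual of the oscillator representations of quantum affine orthosymplectic (super)algebras. Each end of the affine Dynkin diagram gives a quantum homogeneous space of $GL_\ell$. We prove that, in a stable range, the oscillator category of level $\ell$ is equivalent to the category of equivariant bimodules over these two spaces. The bimodule category is also the infinite rank limit of categories of finite-dimensional representations. For the pair $C^{(1)}$, $D^{(1)}$ it is the category of Harish-Chandra modules over the quantum group $GL_\ell(\mathbb R)$. As an application we obtain a Langlands classification for this and five other families, with a Kazhdan--Lusztig type multiplicity formula for quantum $GL_\ell(\mathbb R)$.
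\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Howe duality \cite{Ho} describes the $\ell$-th tensor power of a spin or oscillator representation by means of a second group, such as $O_\ell$ or $Sp_\ell$. Two Lie algebras with the same partner have matching categories of representations. This explains the classical spin-oscillator correspondence, which is also a special case of super duality \cite{CL,CLW}.

Kwon, Lee and Okado lifted the correspondence to quantum affine algebras \cite{KLO24,KLO26}. They define categories of $q$-oscillator representations over a family of quantum affine superalgebras and construct irreducible objects by fusion. They then show that truncation functors match these objects with finite-dimensional irreducible representations. No dual partner appears in their picture. An affine version of $q$-Howe duality is set aside in the introduction of \cite{KLO24}, and a complete quantum affine super duality is left open in that of \cite{KLO26}.

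In this paper we find the partner, for all classical affine types other than $A^{(1)}$. It is a quantization of a double coset space $K'\backslash GL_\ell/K$, where $K'$ and $K$ are the Howe duals of the two ends of the Dynkin diagram.

\subsection{}
A diagram of the types we consider is a chain of type $A$ with two ends $\mf x,\mf y\in\{\mf b,\mf c,\mf d\}$. Together with a parity sequence $\e\in\{0,1\}^n$, it determines an algebra $U_\e$. For constant $\e$ this is an ordinary quantum affine algebra, with parameter $q$ for $\e=(0^n)$ and $\tq=-q^{-1}$ for $\e=(1^n)$:
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cccccc}
(\mf x,\mf y)&(\mf c,\mf c)&(\mf d,\mf d)&(\mf b,\mf b)&(\mf c,\mf b)&(\mf d,\mf b)&(\mf c,\mf d)\\ \hline
\e=(0^n)&C_n^{(1)}&D_n^{(1)}&D_{n+1}^{(2)}&A_{2n}^{(2)}&B_n^{(1)}&A_{2n-1}^{(2)}\\
\e=(1^n)&D_n^{(1)}&C_n^{(1)}&D_{n+1}^{(2)}&B_n^{(1)}&A_{2n}^{(2)}&A_{2n-1}^{(2)}
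\end{array}
\end{equation}
Let $\mc O^\ell_\e$ be the oscillator category of level $\ell$ (Definition \ref{df:O}). Proposition \ref{prop:compare} identifies it with the category of \cite{KLO26} in the stable range. For $\e=(1^n)$ it consists of the modules whose weights have coordinates in $\{-\frac\ell2,1-\frac\ell2,\dots,\frac\ell2\}$.

On the dual side, let $t_{ij}$ be the standard generators of the quantized coordinate ring $\kk_q[GL_\ell]$. Let $A_{\mf b}$, $A_{\mf c}$, $A_{\mf d}$ be the subalgebras generated by $\det_q^{-2}$ together with, respectively,
\begin{equation}\label{eq:gens}
\sum_i t_{ij},\qquad \sum_i t_{ij}t_{ik},\qquad \sum_i\,(t_{2i,j}t_{2i-1,k}-q\,t_{2i-1,j}t_{2i,k})
\qquad(1\le j,k\le \ell).
\end{equation}
Here and below, $\ell$ is even whenever $\mf d$ occurs. The last two algebras are Noumi's quantizations of the symmetric spaces attached to $O_\ell$ and $Sp_\ell$ \cite{No}. All three are stable under the right regular action of $U_q(\mf{gl}_\ell)$. Put
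\[
\HC_\ell=\{\,U_q(\mf{gl}_\ell)\text{-equivariant }(A_{\mf x},A_{\mf y})\text{-bimodules}\,\},
\]
where the underlying modules are direct sums of finite-dimensional simple modules $V_\la$ with integral weights.

\begin{thm}\label{thm:A}\mbox{}
\begin{itemize}
\item[(1)] If $\e$ has at least $\ell+6$ zeros, then $\HC_\ell\simeq \mc O^\ell_\e$. The module attached to $Z\in\HC_\ell$ has character $\sum_\la[Z:V_\la]\,hs_\la$, where $\la$ runs over partitions with at most $\ell$ parts and $hs_\la$ is the hook Schur polynomial.
\item[(2)] There are exact functors $\Phi_n:\HC_\ell\to\mc O^\ell_{(1^n)}$ $(n\ge6)$ which induce an equivalence $\HC_\ell\simeq\varprojlim_n\mc O^\ell_{(1^n)}$, the limit being taken along truncation functors.
\end{itemize}
\end{thm}

The category $\HC_\ell$ does not involve $\e$. Hence Theorem \ref{thm:A} contains a super duality equivalence for every column of \eqref{eq:table}, and for all the superalgebras in between.

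Equivariant bimodules over a quantum symmetric space correspond, through Takeuchi's equivalence \cite{Ta}, to modules over the Drinfeld double of a coideal. De Commer and Dzokou Talla \cite{DD} use this double to quantize real groups, and they treat $SL_2(\mathbb R)$. Accordingly we call the objects of $\HC_\ell$ \emph{Harish-Chandra modules}. The cases $(\mf c,\mf c)$ and $(\mf d,\mf d)$ are the quantum groups $GL_\ell(\mathbb R)$ and $GL_{\ell/2}(\mathbb H)$. Only the bimodule definition is used in the proofs.

Theorem \ref{thm:A} lets us bring the theory of quantum affine algebras to bear on these quantum real groups. In Section \ref{sec:Langlands} we construct a set $\mathscr D$ of objects of $\HC_1$ and $\HC_2$ which play the role of discrete series. We also define a product $\HC_\ell\times\HC_{\ell'}\to\HC_{\ell+\ell'}$ which plays the role of parabolic induction.

\begin{thm}\label{thm:B}
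Let $(\mf x,\mf y)$ be any column of \eqref{eq:table}.
\begin{itemize}
\item[(1)] For each multiset $\bd$ in $\mathscr D$ of total level $\ell$, a suitably ordered product $P(\bd)$ of its members has a unique simple quotient $L(\bd)$. The map $\bd\mapsto L(\bd)$ is a bijection onto the isomorphism classes of simple objects of $\HC_\ell$. In particular, each $V_\la$ has finite multiplicity in each simple object.
\item[(2)] $\Phi_nL(\bd)$ is simple or zero, and every finite-dimensional simple $U_{(1^n)}$-module of type $1$ has this form.
\item[(3)] $[P(\bd):L(\bd')]=[\Phi_nP(\bd):\Phi_nL(\bd')]$ for all large $n$.
\end{itemize}
\end{thm}

For quantum $GL_\ell(\mathbb R)$ the multiplicities in (3) are then given by Nakajima's polynomials of type $D$ (Corollary \ref{cor:GLR}). As far as we know, the simple Harish-Chandra modules of this quantum group had been classified only in rank one. Reading Theorem \ref{thm:A} in the other direction, we also get a classification of \emph{all} irreducible oscillator representations in the stable range.

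\subsection{}
The proof of Theorem \ref{thm:A} has three steps.

\subsubsection*{Step 1.} Howe duality of type $A$ turns a module in $\mc O^\ell_\e$ into a polynomial $U_q(\mf{gl}_\ell)$-module $X$. The generators at the two end nodes commute with most of the type $A$ part. They therefore become natural transformations on the left and on the right of $X$, which do not see the middle of $\e$. Odd reflections then let us assume that both ends have parity $1$.

\subsubsection*{Step 2.} With parity $1$, each end generates a quantum group of finite type which acts semisimply. This forces $X$ to satisfy every relation that holds on a Fock space. So each end gives a module category over the polynomial representations of $GL_\ell$.

\subsubsection*{Step 3.} The square of the determinant is trivial in both module categories, so we may pass to rational representations, which have duals. Each module category is then the category of free modules over an algebra, and we identify this algebra with $A_{\mf x}$ or $A_{\mf y}$. The commutation of the nodes $0$ and $n$ becomes the bimodule axiom.

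\subsection{}
The closest earlier results are in type $A$. They are the Schur--Weyl duality of Chari and Pressley \cite{CP96}, its super version by Kwon and Lee \cite{KL20}, and the work of Cautis and Kamnitzer \cite{CK} relating quantum loop algebras to equivariant modules over $\kk_q[SL_\ell]$. For a single end, $q$-Howe dualities with coideal subalgebras are due to Sartori and Tubbenhauer \cite{ST} and to Wenzl \cite{We}. Module categories are used for the same coideals in \cite{ST,SSS}. Classical relatives of $\Phi_n$ are the functors of Khoroshkin and Nazarov \cite{KN} and of Ciubotaru and Trapa \cite{CT}.

We borrow the use of odd reflections from \cite{CL}, the truncation functor from \cite{KY,KL20}, and the idea of truncating the fusion construction from \cite{KLO24,KLO26}. The passage from a module category to an algebra is Ostrik's \cite{Os}. We do not claim that the bound $\ell+6$ is optimal, and we study tensor products only for $\e=(1^n)$.

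\subsection*{Organization}
Section \ref{sec:def} introduces the algebras and categories. Section \ref{sec:parity} carries out \emph{Step 1}, and Section \ref{sec:Howe} carries out \emph{Steps 2} and \emph{3}. Theorem \ref{thm:B} is proved in Section \ref{sec:Langlands}.

\section{Quantum affine superalgebras and oscillator categories}\label{sec:def}

\subsection{Generalized quantum groups with two ends}
Let $\kk$ be an algebraic closure of $\mathbb C(q)$, and $[m]=(q^m-q^{-m})/(q-q^{-1})$. We use the following notation:
\begin{itemize}
\item[$\bullet$] $\tq=-q^{-1}$ and $\mathbf v=\sqrt{-1}\,q^{-1/2}$, so that $\mathbf v^2=\tq$,
\item[$\bullet$] $\e=(\e_1,\dots,\e_n)\in\{0,1\}^n$, with $q_i=q$ if $\e_i=0$ and $q_i=\tq$ if $\e_i=1$,
\item[$\bullet$] $P=\bigoplus_{i=1}^n\Z\de_i=\Z^n$ and $\bq(\mu,\nu)=\prod_iq_i^{\mu_i\nu_i}$,
\item[$\bullet$] $I=\{0,\dots,n\}$ and $\alpha_i=\de_{i+1}-\de_i$ for $0<i<n$,
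\item[$\bullet$] $\alpha_n=-\de_n$ if $\mf y=\mf b$;\ \ $\alpha_n=-2\de_n$ if $(\mf y,\e_n)=(\mf c,0),(\mf d,1)$;\ \ and $\alpha_n=-\de_{n-1}-\de_n$ if $(\mf y,\e_n)=(\mf c,1),(\mf d,0)$,
\item[$\bullet$] $\alpha_0=\de_1$, $2\de_1$ or $\de_1+\de_2$, by the same rule applied to $(\mf x,\e_1)$.
\end{itemize}

For $J\subsetneq I$, let $U_J$ be the algebra generated by the group elements $k_\mu$ $(\mu\in P)$ and by $e_i,f_i$ $(i\in J)$, with the relations
\[
k_\mu e_ik_{-\mu}=\bq(\mu,\alpha_i)e_i,\qquad k_\mu f_ik_{-\mu}=\bq(\mu,\alpha_i)^{-1}f_i,\qquad [e_i,f_j]=\de_{ij}\frac{k_i-k_i^{-1}}{q-q^{-1}},
\]
where $k_i=k_{\alpha_i}$. In addition, the $e_i$ and the $f_i$ satisfy the relations of the Nichols algebra of $(\bq(\alpha_i,\alpha_j))_{i,j\in J}$, that is, the radical of Lusztig's bilinear form is zero.

We write $U^{\gl}_\e$, $U^L_\e$, $U^R_\e$ for $U_J$ with $J=I\setminus\{0,n\}$, $I\setminus\{n\}$, $I\setminus\{0\}$. For $n\ge6$, let $U_\e$ be the amalgam of $U^L_\e$ and $U^R_\e$ over $U_\e^{\gl}$, subject to the relations that $e_0,f_0$ commute with $e_n,f_n$. We use the comultiplication
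\[
\Delta(k_\mu)=k_\mu\ot k_\mu,\qquad\Delta(e_i)=1\ot e_i+e_i\ot k_i^{-1},\qquad \Delta(f_i)=f_i\ot1+k_i\ot f_i,
\]
and the anti-involution $\tau$ which exchanges $e_i$ with $f_i$ and fixes $k_\mu$.

The algebras of \cite{KLO26} are the cases $(\mf x,\mf y)=(\mf b,\mf b)$ and $(\mf c,\mf b)$, by \cite[Proposition 2.3]{KLO26}. They differ from ours by a rescaling of $e_0,e_n$ and by an extra generator $k_\La$, whose action is determined by the weights.

We need one consequence of the Serre presentation in finite type \cite{Ya,AAY}.
\begin{itemize}
\item[(S)] Suppose $\e_{n-2}=\e_{n-1}=\e_n$. Then, apart from the relations with the $k_\mu$, the algebra $U^R_\e$ is presented by
\begin{itemize}
\item the relations of $U^{\gl}_\e$,
\item those of the Drinfeld--Jimbo algebra on the nodes $n-2,n-1,n$,
\item the commutation of $e_n,f_n$ with $e_j,f_j$ for $1\le j\le n-3$.
\end{itemize}
The mirror statement holds for $U^L_\e$.
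\end{itemize}

\begin{lem}\label{lem:odd}
If $\e'$ is a permutation of $\e$, there is an isomorphism $U_\e\cong U_{\e'}$ which permutes the $k_{\de_i}$ accordingly. It is induced by compatible isomorphisms of $U^{\gl}$, $U^L$ and $U^R$.
\end{lem}
\pf We may assume that $\e'$ is obtained by exchanging $\e_i\ne\e_{i+1}$. Then $\bq(\alpha_i,\alpha_i)=-1$. Call $j\neq i$ adjacent to $i$ if $\bq(\alpha_i,\alpha_j)^2\ne1$.

By \cite[Theorem 6.11]{He}, for $i\in J$ the algebra $U_J$ is isomorphic to the one attached to the simple roots $-\alpha_i$, $\alpha_j+\alpha_i$ ($j$ adjacent) and $\alpha_j$ (the other $j$). The isomorphism fixes $k_\mu$, and it fixes $e_j,f_j$ for non-adjacent $j\ne i$. For adjacent $j$, it and its inverse send $e_j,f_j$ to $q$-commutators of $e_i,e_j$ and of $f_i,f_j$. The formulas do not depend on $J$.

Exchanging $\de_i$ and $\de_{i+1}$ turns the new roots into the simple roots for $\e'$. For example, when $i=n-1$, the roots $\alpha_n=-\de_n$, $-2\de_n$, $-\de_{n-1}-\de_n$ become $-\de_n$, $-\de_{n-1}-\de_n$, $-2\de_n$, as the change of $\e_n$ requires.

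Finally, if $i$ is adjacent to $0$, then $i\le2\le n-3$. In this case $e_n,f_n$ are fixed and commute with $e_i,f_i$. The same holds at the other end, so the commutation of the nodes $0$ and $n$ is preserved.
\qed

\subsection{Howe duality of type $A$}
Let $\W_\e$ have the basis $|\bm\rangle$, where $\bm\in\Z_+^n$ and $m_i\le1$ whenever $\e_i=1$. It is a $U^{\gl}_\e$-module by
\[
e_i|\bm\rangle=[m_i]\,|\bm+\alpha_i\rangle,\qquad f_i|\bm\rangle=[m_{i+1}]\,|\bm-\alpha_i\rangle,\qquad k_{\de_i}|\bm\rangle=q_i^{m_i}|\bm\rangle,
\]
where a forbidden vector is read as $0$ \cite[Proposition 2.5]{KLO26}.

For a partition $\la$, let $hs_\la$ be the hook Schur polynomial in $x_1,\dots,x_n$, with $x_i$ of parity $\e_i$. If $hs_\la\neq0$, it is the character of a simple $U^{\gl}_\e$-module $\mathbb V_\la(\e)$ \cite{BKK,KY}. This happens whenever $\la$ has at most as many parts as $\e$ has zeros. For $\e=(1^n)$ it happens exactly when $\la_1\le n$.

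Fix $\ell\ge1$, and let
\begin{itemize}
\item[$\bullet$] $\bU=U^{\gl}_{(0^\ell)}=U_q(\mf{gl}_\ell)$, with generators now denoted by $E_j,F_j$,
\item[$\bullet$] $\Rep$ (resp.\ $\Pol$): the category of finite-dimensional $\bU$-modules with weights in $\Z^\ell$ (resp.\ $\Z_+^\ell$),
\item[$\bullet$] $\Rep^+$, $\Pol^+$: the categories of arbitrary direct sums of such modules,
\item[$\bullet$] $V_\la=\mathbb V_\la(0^\ell)$, and $\one$ the trivial module,
\item[$\bullet$] $S_0=\bigoplus_m S_0^m=\W_{(0^\ell)}$, graded by the sum of the entries,
\item[$\bullet$] $S_1=\bigoplus_m\La^m$: the $\bU$-module given by the same formulas on the $0/1$ vectors,
\item[$\bullet$] $S^{\bm}=S_{\e_1}^{m_1}\ot\cdots\ot S_{\e_n}^{m_n}$, written $\La^{\bm}$ when $\e=(1^n)$.
\end{itemize}
The Fock space $\mc F_\e=\W_\e^{\ot\ell}$ has a basis indexed by $\ell\times n$ matrices, with one row for each tensor factor. Reading the matrices by columns identifies $\mc F_\e$ with the $\bU$-module $\bigoplus_\bm S^\bm$. The next lemma is a form of quantum Howe duality \cite{CKM,TVW}. We include a proof for our conventions.

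\begin{lem}\label{lem:typeA}
The actions of $\bU$ and $U^{\gl}_\e$ on $\mc F_\e$ commute, and
\[
\mc F_\e\cong\bigoplus_\la V_\la\ot\mathbb V_\la(\e).
\]
The operators $e_i,f_i$ act only on the factors $i$ and $i+1$ of $S^\bm$, by maps which depend only on $\e_i,\e_{i+1}$.
\end{lem}
\pf The last assertion is clear from the comultiplication. The terms of $f_i$ outside rows $j,j+1$, and the terms of $E_j,F_j$ outside columns $i,i+1$, commute termwise with the other operator. So it suffices to take $\ell=n=2$ and a matrix $(a,b;c,d)$.

For a column of parity $\e_i$, write $[m+1]'$ for $[m+1]$ if the entry $m+1$ is allowed, and for $0$ otherwise. Then
\[
[m+1]'-q_i^{\mp1}[m]=q^{\pm m},\qquad [m+1]'-q^{\mp1}[m]=q_i^{\pm m}.
\]
In $[F,f]$ everything cancels in pairs except the coefficient of $(a+1,b;c,d-1)$. This coefficient is
\begin{multline*}
[d]\Big(q_1^{-a}q_2^b\big([c+1]'-q_1^{-1}[c]\big)-q^{c-a}\big([b+1]'-q^{-1}[b]\big)\Big)\\
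=[d]\,q_2^bq^c(q_1^{-a}-q^{-a}).
\end{multline*}
It vanishes, because $a=0$ if $\e_1=1$. In $[E,f]$ the remaining coefficient is that of $(a,b-1;c+1,d)$. It equals $[b]\,q_1^{-a}q^{-d}(q^{b-1}-q_2^{b-1})=0$. Rotating the matrices by $180^\circ$ exchanges $e\leftrightarrow f$ and $E\leftrightarrow F$, which gives the other two relations.

By the Cauchy identity, the multiplicity space of $V_\la$ has character $hs_\la$. The characters of simple highest weight modules are linearly independent, so this space is $\mathbb V_\la(\e)$.
\qed\smallskip

For $X\in\Rep^+$ and $Y\in\Rep$, write $X[Y]=\Hom_\bU(Y,X)$. By semisimplicity, every contravariant linear functor from $\Rep$ (resp.\ $\Pol$) to vector spaces is of the form $X[-]$, for an object $X$ of $\Rep^+$ (resp.\ $\Pol^+$) which is unique up to isomorphism. For $X\in\Pol^+$ put
\[
X(\e)=\bigoplus_\bm X[S^\bm],\qquad u\cdot\xi=\xi\circ\tau(u)\quad(u\in U_\e^{\gl}).
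\]
Lemma \ref{lem:typeA} and the density theorem give the following.

\begin{cor}\label{cor:typeA}\mbox{}
\begin{itemize}
\item[(1)] Every $\bU$-linear map $S^\bm\to S^{\bm'}$ is induced by an element of $U^{\gl}_\e$.
\item[(2)] If $hs_\la\neq 0$, then $V_\la(\e)\cong\mathbb V_\la(\e)$ and $V_\la$ is a summand of some $S^\bm$. Otherwise $V_\la(\e)=0$.
\item[(3)] If $\e$ has at least $\ell$ zeros, then $X\mapsto X(\e)$ is fully faithful on $\Pol^+$.
\end{itemize}
\end{cor}

\subsection{The category $\mc O^\ell_\e$}
A module $M$ has \emph{level} $\ell$ if $M=\bigoplus_{\bm\in\Z_+^n}M_\bm$ and $k_{\de_i}$ acts on $M_\bm$ by $\mathbf v^{-\ell}q_i^{m_i}$. For $U^{\gl}_\e$ the factor $\mathbf v^{-\ell}$ is a twist by a one-dimensional module, which we suppress.

\begin{df}\label{df:O}{\rm
$\mc O^\ell_\e$ is the category of $U_\e$-modules of level $\ell$ whose restriction to $U^{\gl}_\e$ is a direct sum of modules $\mathbb V_\la(\e)$, where $\la$ has at most $\ell$ parts. Equivalently, the restriction is $X(\e)$ for some $X\in\Pol^+$.}
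\end{df}

For $\e=(1^n)$ the condition says that all weights $\bm$ lie in $[0,\ell]^n$. In the usual coordinates $\varepsilon_i=-\de_i$, the weight $\bm$ is $\sum_i(\frac\ell2-m_i)\varepsilon_i$.

\section{Changing the parity sequence}\label{sec:parity}

\subsection{Boundary structures}
Fix $\sigma\in\{0,1\}$. In this subsection, $S^a$ and $S^b$ are formed with all parities equal to $\sigma$.

\begin{df}\label{df:structure}{\rm
A \emph{right structure} on $X\in\Pol^+$ is a pair of operators $e,f$ on $\bigoplus_{b\in\Z_+^2}X[Y\ot S^b]$, natural in $Y\in\Pol$, with the following property. For every $Y$, these operators (applied to $Y\ot S^{b_1}$) and $U^{\gl}_{(\sigma^3)}$ make
\[
\bigoplus_{b\in\Z_+^3}X[Y\ot S^b]
\]
a $U^R_{(\sigma^3)}$-module of level $\ell$. A \emph{left structure} is defined in the same way, using $X[S^a\ot Y]$ and $U^L_{(\sigma^3)}$.

Let $\mc B_\sigma$ be the category of objects of $\Pol^+$ with a left and a right structure which commute on $\bigoplus_{a,b\in\Z_+^2}X[S^a\ot Y\ot S^b]$ for every $Y$.}
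\end{df}

\begin{prop}\label{prop:local}
Let $\e=(\sigma^3,\mu,\sigma^3)$, where $\mu$ is any parity sequence. Then $X\mapsto X(\e)$ is an exact functor $\mc B_\sigma\to\mc O^\ell_\e$. It is an equivalence if $\mu$ has at least $\ell$ zeros.
\end{prop}
\pf Let $e_n,f_n$ act on $X(\e)$ by the right structure, with $Y=S_{\e_1}^{m_1}\ot\cdots\ot S_{\e_{n-2}}^{m_{n-2}}$. For $j\le n-3$, the operators $e_j,f_j$ are induced by morphisms between such objects $Y$. By naturality they commute with $e_n,f_n$. Hence $X(\e)$ is a $U^R_\e$-module by (S). Likewise it is a $U^L_\e$-module, and the two end nodes commute.

Now let $\mu$ have at least $\ell$ zeros, and let $M=X(\e)$ belong to $\mc O_\e^\ell$. For $b\in\Z_+^2$, let $X_b\in\Pol^+$ represent the functor $Y\mapsto X[Y\ot S^b]$. Put $\e'=(\e_1,\dots,\e_{n-2})$. As a $U^{\gl}_{\e'}$-module, $M=\bigoplus_bX_b(\e')$.

The operators $e_n,f_n$ are $U^{\gl}_{\e'}$-linear. By Corollary \ref{cor:typeA}(3), they come from unique morphisms between the $X_b$, that is, from unique natural operators $e,f$. The same holds on the left.

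The identities required in Definition \ref{df:structure} are natural in $Y$. They hold whenever $Y$ is a product $S^{\bm}$ formed with the sequence $\mu$ (take the unused entries to be $0$). Every simple object of $\Pol$ is a summand of such a product, so the identities hold for all $Y$. Thus $X\in\mc B_\sigma$.

Finally, a $U_\e^{\gl}$-linear map comes from a unique $\bU$-linear map. By the same uniqueness, it commutes with the end nodes exactly when that map respects both structures.
\qed

\begin{cor}\label{cor:indep}
If $\e$ has at least $\ell+6$ zeros, then there is an equivalence $\mc O^\ell_\e\simeq\mc B_1$ which preserves the isomorphism class of the underlying object $X\in\Pol^+$.
\end{cor}
\pf Pulling back along an isomorphism of Lemma \ref{lem:odd} preserves the level. It sends $\mathbb V_\la(\e')$ to a simple module with character $hs_\la$, which must be $\mathbb V_\la(\e)$. So we may permute $\e$ freely.

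Write a permutation of $\e$ as $(0^3,\mu,0^3)$, where $\mu$ has at least $\ell$ zeros. By Proposition \ref{prop:local},
\[
\mc O^\ell_{(0^3,\mu,0^3)}\simeq\mc B_0\simeq\mc O^\ell_{(0^3,\mu,1^6,0^3)}\simeq\mc O^\ell_{(1^3,\mu,0^6,1^3)}\simeq\mc B_1.
\]
\qed

\subsection{Truncation}
For $n\ge6$ and $M\in\mc O^\ell_{(1^{n+1})}$, put
\[
\tr\,M=\bigoplus_{\bm:\ m_4=0}M_\bm,
\]
and delete the fourth entry of each weight. Let $e_i,f_i\in U_{(1^n)}$ act by $e_i,f_i$ if $i<3$, by $e_4e_3,\,f_3f_4$ if $i=3$, and by $e_{i+1},f_{i+1}$ if $i>3$. Write $\Phi_n:\mc B_1\to\mc O^\ell_{(1^n)}$ for the functor $X\mapsto X(1^n)$.

\begin{prop}\label{prop:limit}
The functor $\tr:\mc O^\ell_{(1^{n+1})}\to\mc O^\ell_{(1^n)}$ is well defined and exact, and it commutes with tensor products. We have $\tr\circ\Phi_{n+1}=\Phi_n$, and $\mc B_1\simeq\varprojlim_n\mc O^\ell_{(1^n)}$.
\end{prop}
\pf The operators $e_4$ and $f_3$ kill all vectors with $m_4=0$. So on $\tr(M\ot N)=\tr\,M\ot\tr\,N$ we have
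\begin{align*}
\Delta(e_4e_3)&=1\ot e_4e_3+e_4e_3\ot(k_3k_4)^{-1},\\
\Delta(f_3f_4)&=f_3f_4\ot1+k_3k_4\ot f_3f_4 .
\end{align*}
Clearly $\tr\,\W_{(1^{n+1})}=\W_{(1^n)}$. Hence $\tr\,\mc F_{(1^{n+1})}=\mc F_{(1^n)}$, and $\tr\,X(1^{n+1})=X(1^n)$ for every $X\in\Pol^+$. This gives the relations of $U^{\gl}_{(1^n)}$ on $\tr\,M$. The other relations follow from (S), since the end nodes commute with the nodes $3$ and $4$.

Let $(M_n)$ be an object of the inverse limit. As a $U^{\gl}_{(1^n)}$-module, $M_n=X_n(1^n)$, where $X_n$ is a sum of modules $V_\la$ with $\la_1\le n$. The isomorphism $\tr\,M_{n+1}\cong M_n$ identifies $X_n$ with the corresponding part of $X_{n+1}$. Put $X=\bigcup_nX_n$, so that $M_n=X(1^n)$.

As in Proposition \ref{prop:local}, the end nodes of $M_n$ define natural operators for those $Y$ whose constituents satisfy $\la_1\le n-2$. These operators are compatible as $n$ grows. They satisfy the required identities, because every simple $Y$ is a summand of some $\La^\bm$. Morphisms are treated in the same way.
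\qed

\subsection{Comparison with the oscillator categories}
Everything above remains valid if we forget the node $0$ and keep only $U^R_\e$ and right structures. Call a partition $\la$ \emph{allowed} if
\[
2\la'_1\le\ell\quad(\mf y=\mf b,\mf d),\qquad\qquad \la_1'+\la_2'\le\ell\quad(\mf y=\mf c).
\]
Let $\mc V^{\la}_\e$ be the simple highest weight $U^R_\e$-module of level $\ell$ with the same highest weight as $\mathbb V_\la(\e)$.

\begin{prop}\label{prop:compare}
Let $\e$ have at least $\ell+6$ zeros. A $U_\e$-module of level $\ell$ belongs to $\mc O^\ell_\e$ if and only if its restriction to $U^R_\e$ is a direct sum of modules $\mc V^\la_\e$ with $\la$ allowed.
\end{prop}
\pf Consider the one-sided category for $(1^n)$. It is semisimple, since its objects are integrable modules in finite type.

By Weyl group symmetry, the truncation of a simple module has the character of its subspace $m_1=0$. This subspace is zero, or it is the simple module whose highest weight is obtained by deleting the first entry. So the inverse limit is also semisimple.

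Its simple objects are indexed by the $\la$ for which $(0,\dots,0,\la'_r,\dots,\la'_1)$ is dominant, that is, by the allowed $\la$. The part of lowest degree in the object indexed by $\la$ is $V_\la$. The one-sided form of Corollary \ref{cor:indep} therefore sends it to a simple module whose part of lowest degree is $\mathbb V_\la(\e)$. This module is $\mc V^\la_\e$.
\qed\smallskip

For $\mf y=\mf b$, the $\mc V^\la_\e$ are the modules $\mc V_\e^{(\la,\ell)}$ of \cite[Section 5.2]{KLO26}. So in the stable range, the level $\ell$ part of the category $^{\mf x}\widehat{\mc O}^{\,\mf b}_{\mathrm{osc},\e}$ of \cite{KLO26} consists of the objects of $\mc O^\ell_\e$ with finite-dimensional weight spaces.

\section{Howe duality}\label{sec:Howe}
In this section all parities equal $1$. We treat the right end, the left end being its mirror image.

\subsection{The Fock space}
Let $\ell_0=2$ if $\mf y=\mf d$, and $\ell_0=1$ otherwise. On $\W_{(1^n)}^{\ot\ell_0}$, let $f_n$ fill the columns in the support of $\alpha_n$ if they are all empty, and act by zero otherwise. Let $e_n$ be a nonzero multiple of the reverse operation.

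At level $\ell_0$, the element $k_n$ acts by $\kappa$ when these columns are empty, by $\kappa^{-1}$ when they are full, and by $1$ otherwise. Here $\kappa=\mathbf v,\tq,\tq^{\,2}$ for $\mf y=\mf b,\mf c,\mf d$. So the relation for $[e_n,f_n]$ holds for a suitable multiple.

For $j<n$, the operators $e_n$ and $f_j$ either act on disjoint columns, or both of their products vanish. The same is true of $f_n$ and $e_j$. The Serre relations then follow from integrability \cite[Proposition B.1]{KMPY}.

Taking tensor powers, we make $\mc F_n=\mc F_{(1^n)}$ a $U^R_{(1^n)}$-module of level $\ell$. It has the following properties.
\begin{itemize}
\item[(i)] $e_n$ and $f_n$ act as $\id\ot\mathsf e$ and $\id\ot\mathsf f$, where $\mathsf e,\mathsf f$ are linear operators on $\bigoplus_{b\in\Z_+^2}\La^b$ which do not depend on $n$.
\item[(ii)] Every simple module with weights in $[0,\ell]^n$ occurs in $\mc F_n$.
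\end{itemize}
Property (i) follows from the comultiplication. Property (ii) is a statement about characters. For $\mf y=\mf c,\mf d$ it is classical skew Howe duality \cite{Ho}, and for $\mf y=\mf b$ it is \cite[Proposition 5.4]{KLO26}.

Let $\Sigma=\La^b$, where $b$ consists of the last two entries of $-\alpha_n$. Thus $\Sigma=\La^1$, $\La^1\ot\La^1$, $\La^2$ for $\mf y=\mf b,\mf c,\mf d$. Let $\omega:\Sigma\to\one$ be the restriction of $\mathsf e$. Write $v_i$ and $v_{\{i,j\}}$ for the standard basis vectors of $\La^1$ and $\La^2$. The comultiplication gives, respectively,
\begin{equation}\label{eq:omega}
\omega=\sum_ic_i\,v_i^*,\qquad \omega=\sum_ic_i\,v_i^*\ot v_i^*,\qquad \omega=\sum_ic_i\,v_{\{2i-1,2i\}}^*,
\end{equation}
with all $c_i\neq0$.

\subsection{Two module categories}
Let $\N$ be the category with the same objects as $\Rep$, whose morphisms are the linear combinations of composites of
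\begin{itemize}
\item[$\bullet$] $\bU$-linear maps,
\item[$\bullet$] the maps $\id_W\ot\mathsf e$ and $\id_W\ot\mathsf f$ from $W\ot\La^b$ to $W\ot\La^{b'}$, for $W\in\Rep$.
\end{itemize}
Thus $\N(Y,Y')$ is a subspace of $\Hom_\kk(Y,Y')$, and $\N$ is closed under $\id_W\ot-$. Define $\N_+$ in the same way, using only objects of $\Pol$. The left end gives categories $\N'$ and $\N'_+$, which are closed under $-\ot\id_W$.

By a \emph{presheaf} we mean a contravariant linear functor to vector spaces. Suppose that $X[-]$ is extended to presheaves on both $\N'$ and $\N$ (or on both $\N'_+$ and $\N_+$). We say that these presheaves \emph{commute} if, for all $\psi'\in\N'(Y_1,Y_1')$ and $\psi\in\N(Y_2,Y_2')$, the two maps
\[
X[Y_1'\ot Y_2']\longrightarrow X[Y_1\ot Y_2]
\]
obtained by applying $\psi'\ot\id$ and $\id\ot\psi$ in the two orders are equal.

\begin{lem}\label{lem:presheaf}
Right structures on $X\in\Pol^+$ are the same as extensions of $X[-]$ to a presheaf on $\N_+$. Objects of $\mc B_1$ are the same as commuting pairs of such extensions to $\N'_+$ and $\N_+$.
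\end{lem}
\pf Given a presheaf, let $e$ and $f$ be the actions of $\id\ot\mathsf f$ and $\id\ot\mathsf e$. This is a right structure, because the relations hold on the Fock space.

Conversely, take a right structure. A formal linear combination $w$ of composites of generators of $\N_+$ defines a linear map $\overline w:Y\to Y'$ and an operator $w^X:X[Y']\to X[Y]$. We must show that $\overline w=0$ implies $w^X=0$.

Each object of $\Pol$ is a summand of a direct sum of modules $\La^\bm$. By naturality, we may therefore assume that every object occurring in $w$, including the objects $W$, is of the form $\La^\bm$. After adding factors $\La^0$ on the left, the sources and targets of all the generators have the same number $n$ of factors.

By Corollary \ref{cor:typeA}(1) and property (i), there is an element $u$ of the modified form of $U^R_{(1^n)}$ such that $u$ acts on $\mc F_n$ by $\overline w$, and $\tau(u)$ acts on $X(1^n)$ by $w^X$. Suppose $\overline w=0$. By (ii), $u$ kills every simple module with weights in $[0,\ell]^n$. So does $\tau(u)$, since these modules are isomorphic to their $\tau$-duals. As $X(1^n)$ is a direct sum of such modules, $w^X=0$.

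It is enough to check commutation on generators. If one of the two generators is $\bU$-linear, the condition is naturality. Otherwise it is the last condition of Definition \ref{df:structure}.
\qed\smallskip

Let $D=\La^\ell\ot\La^\ell$. This module is one-dimensional, and $E_j$, $F_j$ and the Cartan elements in their comultiplication act on it as they do on $\one$. So we may identify $Y(k)=Y\ot D^{\ot k}$ with $Y$ as a vector space, and then
\[
(Y_1\ot Y_2)(j+k)=Y_1(j)\ot Y_2(k).
\]
A linear map $\psi:Y\to Y'$ will be written $\psi(k)$ when it is viewed as a map $Y(k)\to Y'(k)$. Let $\theta:Y\to Y(1)$ be the identity map of the underlying vector space.

\begin{lem}\label{lem:rational}\mbox{}
\begin{itemize}
\item[(1)] The inclusion $\N_+\to\N$ is an equivalence, and so is $\N'_+\to\N'$.
\item[(2)] Taking polynomial parts is an equivalence from the category of objects $Z\in\Rep^+$ with commuting presheaves on $\N'$ and $\N$, onto $\mc B_1$.
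\end{itemize}
\end{lem}
\pf (1) By $\mf{sl}_2$-theory, suitable powers of $\mathsf f$ and $\mathsf e$ are mutually inverse, up to a scalar. For $\mf y=\mf c$ they are maps between $\one$ and $D$. For $\mf y=\mf b,\mf d$ they are maps between $\one$ and $\La^\ell$, and we apply them twice. Hence $\theta$ is an isomorphism in $\N$, and also in $\N_+$ when $Y\in\Pol$. In particular the inclusion is essentially surjective.

The twist by $k$ of the generator $\id_W\ot\mathsf e$ is the generator $\id_{W(k)}\ot\mathsf e$, and similarly for the other generators. So for any $\psi\in\N(Y,Y')$, the map $\psi(k)$ lies in $\N_+$ for large $k$. If $Y,Y'\in\Pol$, then $\psi=\theta^{-k}\psi(k)\theta^k$ lies in $\N_+$. Thus the inclusion is full.

(2) Let $X\in\mc B_1$. By (1), its presheaf on $\N_+$ extends uniquely to $\N$. This defines $Z\in\Rep^+$ with polynomial part $X$, together with natural isomorphisms $\vartheta:Z[Y(1)]\to Z[Y]$ induced by $\theta$.

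For $\psi'\in\N'(Y,Y')$, choose $k$ such that $\psi'(k)$ lies in $\N'_+$, and let $\psi'$ act on $Z$ by $\vartheta^k\,\psi'(k)^X\,\vartheta^{-k}$. This does not depend on $k$, because $\psi'(k+1)=\psi'(k)\ot\id_D$ commutes with $\id\ot\theta$ on $X$. So we obtain a presheaf on $\N'$. By naturality of $\vartheta$, it extends $Z[-]$.

For $\psi\in\N(Y_2,Y_2')$ and large $j,k$, conjugation by $\vartheta^{j+k}$ turns the actions of $\psi'\ot\id$ and $\id\ot\psi$ on $Z$ into the actions of $\psi'(j)\ot\id$ and $\id\ot\psi(k)$ on $X$. These commute.

The formula for the action of $\psi'$ is forced by commutation with $\id\ot\theta$. So the extension is unique, and morphisms extend uniquely as well.
\qed

\subsection{The quantum homogeneous spaces}
For $\xi\in Y^*$ and $y\in Y$, let $c_{\xi,y}\in\kk_q[GL_\ell]$ be the matrix coefficient $u\mapsto\xi(uy)$. We have
\[
t_{ij}=c_{v_i^*,v_j},\qquad c_{\xi,y}\,c_{\xi',y'}=c_{\xi\ot\xi',\,y\ot y'},\qquad u\cdot c_{\xi,y}=c_{\xi,uy}.
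\]
The map $\xi\mapsto(y\mapsto c_{\xi,y})$ identifies $Y^*$ with $\kk_q[GL_\ell][Y]$.

The subfunctor $Y\mapsto\N(Y,\one)\subset Y^*$ is represented by a submodule $A\subset\kk_q[GL_\ell]$. It is a subalgebra, because $\xi\ot\xi'=\xi\circ(\id\ot\xi')$. Similarly $\N'$ defines a subalgebra $A'$.

\begin{lem}\label{lem:A}
We have $A\cong A_{\mf y}$ and $A'\cong A_{\mf x}$ as $\bU$-module algebras.
\end{lem}
\pf We first show that $\mathsf e:\La^b\to\La^{b'}$ has the form $(\id\ot\omega)\circ g$, with $g$ a $\bU$-linear map.

Work in $\mc F_4$. By $\mf{sl}_2$-theory, a monomial $\phi$ in $f_1,f_2,f_3$ induces an isomorphism $\La^{(0,0,b_1',b_2')}\to\La^{(b_1',b_2',0,0)}$. The operator $\phi$ is $\bU$-linear and commutes with $e_4$. It maps $\La^{(0,0,b_1,b_2)}$ to $\La^{b'}\ot\Sigma$, on which $e_4$ acts as $\id\ot\omega$. Hence $\mathsf e=\phi^{-1}\circ(\id\ot\omega)\circ\phi$. Moving $\phi^{-1}$ past $\id\ot\omega$ gives the claim.

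Next let $\xi\in\N(\La^\bm,\one)$. By Lemma \ref{lem:rational}(1) and the proof of Lemma \ref{lem:presheaf}, $\xi$ is induced by an element of $U^R_{(1^n)}$ for large $n$. No $f_i$ with $i>0$ maps a weight space of $\mc F_n$ nontrivially to the weight $0$. By the triangular decomposition, we may take this element to be a polynomial in $e_1,\dots,e_n$. By the claim, $\xi$ is a linear combination of maps $\omega^{\ot k}\circ g$ with $g$ a $\bU$-linear map.

So the polynomial part of $A$ is generated by the $c_{\omega,y}$ $(y\in\Sigma)$. Since $\theta$ is an isomorphism in $\N$, the algebra $A$ is obtained from its polynomial part by adjoining $\det_q^{-2}$.

For $s_i\in\kk^\times$, the automorphism $t_{ij}\mapsto s_it_{ij}$ commutes with the action of $\bU$. It allows us to assume that $c_i=1$ in \eqref{eq:omega}. We then obtain the generators \eqref{eq:gens}. For $\mf y=\mf d$ we use here the surjection $f_1:\La^1\ot\La^1\to\La^2$, which for $j<k$ sends $v_k\ot v_j$ to $v_{\{j,k\}}$ and $v_j\ot v_k$ to $-q\,v_{\{j,k\}}$.

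The left end is treated in the same way, with the roles of the $e_i$ and the $f_i$ exchanged.
\qed

\medskip\noindent{\bfseries Proof of Theorem \ref{thm:A}.}
The category $\Rep$ is rigid, and $\N$ is closed under $\id_W\ot-$. Write ${}^\vee Y'$ for the dual with evaluation ${}^\vee Y'\ot Y'\to\one$. Then
\[
\N(Y,Y')\cong\N({}^\vee Y'\ot Y,\one)\cong\Hom_\bU(Y,Y'\ot A)\cong\Hom_A(Y\ot A,\,Y'\ot A),
\]
where $\Hom_A$ denotes equivariant right $A$-linear maps. These isomorphisms respect composition; this is the construction of \cite[Theorem 1]{Os}.

The free modules $Y\ot A$ are finitely generated projective generators of the category of right $A$-modules in $\Rep^+$. So extending $Z[-]$ to a presheaf on $\N$ is the same as making $Z$ such a module. For $\xi\in\N(Y_2,\one)$, the morphism $\id_Y\ot\xi$ sends $\varphi\in Z[Y]$ to the map
\[
y\ot y_2\longmapsto\varphi(y)\,c_{\xi,y_2}.
\]
Likewise, presheaves on $\N'$ are left $A'$-module structures, and $\xi'\ot\id_Y$ sends $\varphi$ to $y_1\ot y\mapsto c_{\xi',y_1}\,\varphi(y)$.

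By the first isomorphism above, every morphism of $\N$ is a $\bU$-linear map followed by some $\id\ot\xi$. The mirror statement holds for $\N'$. Hence the two presheaves commute if and only if
\[
\big(c_{\xi',y_1}\,\varphi(y)\big)\,c_{\xi,y_2}=c_{\xi',y_1}\,\big(\varphi(y)\,c_{\xi,y_2}\big)
\]
for all choices, that is, if and only if $Z$ is a bimodule.

Lemmas \ref{lem:rational} and \ref{lem:A} now give $\HC_\ell\simeq\mc B_1$, with $Z$ corresponding to its polynomial part. Part (1) follows from Corollary \ref{cor:indep}, and part (2) from Proposition \ref{prop:limit}.
\qed

\begin{ex}{\rm
Let $(\mf x,\mf y)=(\mf c,\mf c)$ and $\ell=1$. Then $A_{\mf c}=\kk[t^{\pm2}]$, and $\HC_1$ is the category of $\Z/2\Z$-graded $\kk[z^{\pm1}]$-modules. Its simple objects give the two half-spin representations of $D_n^{(1)}$, with spectral parameter.

Let $(\mf x,\mf y)=(\mf d,\mf d)$ and $\ell=2$. Then $A_{\mf d}=\kk[\det_q^{\pm1}]$. A simple object is given by a simple $U_q(\mf{sl}_2)$-module and a nonzero scalar. These objects give the fundamental representations of $C_n^{(1)}$.}
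\end{ex}

\begin{rem}{\rm
The one-sided form of the proof shows that, in the stable range, the finite type oscillator category of level $\ell$ is equivalent to the category of equivariant $A_{\mf y}$-modules. For $\mf y=\mf b$ this identifies a Howe dual of the kind sought in \cite[Remark 5.5]{KLO26}. The group $Sp_{\ell-1}$ proposed there is, for odd $\ell$, the stabilizer in $GL_\ell$ of a generic point of $\mathbb C^\ell\oplus\bigwedge^2\mathbb C^\ell$.}
\end{rem}

\section{Irreducible Harish-Chandra modules}\label{sec:Langlands}
We assume that $(\mf x,\mf y)$ is a column of \eqref{eq:table}, and we identify $\HC_\ell$ with $\varprojlim_n\mc O^\ell_{(1^n)}$. Since $\tr$ commutes with tensor products, we obtain an exact product
\[
\HC_\ell\times\HC_{\ell'}\longrightarrow\HC_{\ell+\ell'},\qquad \Phi_n(Z\ot Z')=\Phi_nZ\ot\Phi_nZ'.
\]
For $a\in\kk^\times$, the shift $M\mapsto M(a)$ multiplies $e_0$ by $a$ and $f_0$ by $a^{-1}$. It also commutes with $\tr$.

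\subsection{Finite-dimensional representations}
We use the following standard facts about $U=U_{(1^n)}$. Weights are ordered by $\alpha_1,\dots,\alpha_n$.
\begin{itemize}
\item[(F1)] On a maximal weight space of an integrable module, the elements of $U$ of weight zero act by commuting operators. If this space is a line, then the simple subquotient containing it is finite-dimensional, and it is determined by the resulting character \cite{CP95,CP98,BN}.
\item[(F2)] The simple finite-dimensional modules correspond bijectively to multisets of fundamental modules. The bijection takes the composition factor of the tensor product which contains the highest weight. The fundamental modules at a node form one orbit under shifts. The stabilizer is $\{1\}$ or $\{\pm1\}$, and it depends only on the type and on the length of the simple root \cite{CP95,CP98,Ka}.
\item[(F3)] Any fundamental modules can be put in a \emph{good order} $M_1,\dots,M_r$, meaning that the normalized $R$-matrix on $M_i(z)\ot M_j$ has no pole at $z=1$ for $i<j$. For any good order, $M_1\ot\cdots\ot M_r$ is generated by its highest weight vector. Its image under the composite of the $R$-matrices is the simple socle of $M_r\ot\cdots\ot M_1$ \cite[Section 9]{Ka}.
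\item[(F4)] The spin fundamental modules are simple over $U^R_{(1^n)}$. The other fundamental modules have highest weights $\omega_i=\varepsilon_1+\dots+\varepsilon_i$. Over $U^R_{(1^n)}$ they are
\[
\bigoplus_{j\ge0}V(\omega_{i-j})\ \ (\mf x=\mf b),\qquad\bigoplus_{j\geq0}V(\omega_{i-2j})\ \ (\mf x=\mf c),\qquad V(\omega_i)\ \ (\mf x=\mf d),
\]
where $\omega_0=0$ and terms with negative index are omitted \cite{HKOTT,Her}.
\end{itemize}

Let $s$ be the number of spin nodes. Thus $s=2$ for $(\mf c,\mf c)$, $s=1$ for $(\mf b,\mf b)$ and $(\mf c,\mf b)$, and $s=0$ otherwise. The weights $\omega_i$ in (F4) are the $\omega_{n-k}$ with $s\le k<n$. We regard the spin modules as objects of level $1$, and the other fundamental modules as objects of level $2$.

\subsection{Discrete series}

\begin{lem}\label{lem:discrete}
For each spin node there is an object of $\HC_1$ whose image under every $\Phi_n$ is a fundamental module at that node. For each $k\ge s$ there is an object $D_k\in\HC_2$ such that $\Phi_nD_k$ is a fundamental module of highest weight $\omega_{n-k}$ if $n>k$, is trivial if $n=k$, and is zero if $n<k$.
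\end{lem}
\pf As in the proof of Proposition \ref{prop:compare}, at level $2$ the truncation sends $V(\omega_i)$ to $V(\omega_{i-1})$ for $i\geq1$, and it sends $V(0)$ to zero. At level $1$ it sends each spin module to the corresponding spin module.

By (F4), the truncation of a fundamental module therefore has the character of the module asserted in the lemma. By (F2) it has such a module as a composition factor, so it is such a module. Since $\tr$ commutes with shifts, every fundamental module of rank $n$ is the truncation of a fundamental module of rank $n+1$. This gives the required compatible systems.
\qed\smallskip

Let $\mathscr D$ be the set of isomorphism classes of all shifts of these objects. We say that a member of $\mathscr D$ is \emph{visible at rank $n$} if $\Phi_n$ sends it to a fundamental module. The stabilizers in (F2) do not depend on the rank. Hence $\Phi_n$ is a bijection from the members of $\mathscr D$ visible at rank $n$ onto the fundamental modules of $U_{(1^n)}$.

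For an ordered multiset $\bd$ in $\mathscr D$, let $P(\bd)$ be the product of its members.

\begin{lem}\label{lem:fusion}
There is an order on $\bd$ for which $P(\bd)$ has a unique simple quotient $L(\bd)$, with the following property. The module $\Phi_nL(\bd)$ is zero if $\Phi_n$ kills a member of $\bd$. Otherwise it is the simple module attached by (F2) to the members visible at rank $n$.
\end{lem}
\pf Consider a normalized $R$-matrix at rank $N$ between two fundamental modules. It acts as the flip on the highest weight space. Being $U^R_{(1^N)}$-linear, it is regular and invertible at $z=1$ on every Weyl conjugate of that space. The highest weight space of a nonzero truncation is such a conjugate.

Suppose that both modules truncate to fundamental modules of rank $n<N$. The intertwiner is unique up to a scalar. So the truncated $R$-matrix is the normalized $R$-matrix of rank $n$, multiplied by a function which is regular and nonzero at $z=1$.

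Thus an order which is good at rank $N$ is good at all smaller ranks, once trivial factors are dropped. There are finitely many orders, so one of them is good at all ranks.

For this order, the composites of $R$-matrices in (F3) are compatible with $\tr$ at large ranks. They define a morphism from $P(\bd)$ to the reversed product. Let $L(\bd)$ be its image. By exactness and (F3), $\Phi_nL(\bd)$ is as stated, and hence $L(\bd)$ is simple.

For large $n$, the module $\Phi_nP(\bd)$ is generated by its one-dimensional highest weight space. So $P(\bd)$ has a unique maximal subobject.
\qed

\subsection{The classification}
Let $\mathbf S_n$ be the quotient of the modified form of $U_{(1^n)}$, at level $\ell$, by the idempotents $1_\bm$ with $\bm\notin[0,\ell]^n$. Its modules are the objects of $\mc O^\ell_{(1^n)}$. Applying $\tr$ to the regular module gives a non-unital homomorphism $\mathbf S_n\to\mathbf S_{n+1}$. So $\HC_\ell$ is the category of modules over the locally unital algebra $\mathbf S=\varinjlim\mathbf S_n$.

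\medskip\noindent{\bfseries Proof of Theorem \ref{thm:B}.}
By Lemma \ref{lem:fusion} and (F2), the $L(\bd)$ are simple and pairwise non-isomorphic.

Let $Z\in\HC_\ell$ be simple. Among the partitions $\la$ with $V_\la\subset Z$, choose one with $|\la|$ minimal, and then with $\la'$ maximal in the dominance order. For large $n$, the weight $\bm=(0,\dots,0,\la'_r,\dots,\la'_1)$ is a maximal weight of $\Phi_nZ$. Truncation identifies the corresponding weight spaces for varying $n$. Call this space $E$.

The space $E$ is a simple module over $1_\bm\mathbf S1_\bm=\varinjlim1_\bm\mathbf S_n1_\bm$, and by (F1) this algebra acts on it commutatively. The algebra has countable dimension, and $\kk$ is uncountable and algebraically closed. Hence $\dim E=1$.

By (F1) and (F2), the simple subquotient of $\Phi_nZ$ containing $E$ is $\Phi_nL(\bd_n)$, for a unique multiset $\bd_n$ whose members are visible at rank $n$. Since $m_1=0$, the total level of $\bd_n$ is $\ell$. The nodes of its members are determined by $\la$.

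The character of $1_\bm\mathbf S_n1_\bm$ on $E$ is the restriction of the character of $1_\bm\mathbf S_{n+1}1_\bm$. So it agrees with the character on the highest weight line of $\Phi_nL(\bd_{n+1})$. By (F1) and (F2), $\bd_{n+1}=\bd_n$ for all large $n$. Call this multiset $\bd$.

Now $1_\bm Z$ and $1_\bm L(\bd)$ are isomorphic nonzero $1_\bm\mathbf S1_\bm$-modules. As $Z$ and $L(\bd)$ are simple, $Z\cong L(\bd)$.

Each $\Phi_nL(\bd)$ is finite-dimensional, so each polynomial $V_\la$ has finite multiplicity in $L(\bd)$. The isomorphism $\vartheta$ extends this to all $V_\la$. This proves (1). Part (2) follows from Lemma \ref{lem:fusion} and (F2).

For (3), choose $n$ such that all members of $\bd'$ are visible at rank $n$. By induction on $\dim\Phi_nP(\bd)$, the object $P(\bd)$ has a finite filtration in which each factor is either simple or killed by $\Phi_n$.

Suppose that $\Phi_nL(\bd'')\cong\Phi_nL(\bd')$, with $\bd''$ of total level $\ell$. The visible members of $\bd''$ then form $\bd'$, and these already have total level $\ell$. So $\bd''=\bd'$, and (3) follows by exactness.
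\qed

\subsection{Quantum $GL_\ell(\mathbb R)$}
Let $(\mf x,\mf y)=(\mf c,\mf c)$. Then $\mathscr D$ consists of the objects $D_\pm(a)$ of level $1$ and the objects $D_k(a)$ $(k\ge2)$ of level $2$, where $a\in\kk^\times$. This is the shape of the Langlands data of $GL_\ell(\mathbb R)$, which are built from characters of $GL_1(\mathbb R)$ and relative discrete series of $GL_2(\mathbb R)$.

\begin{cor}\label{cor:GLR}
Let $(\mf x,\mf y)=(\mf c,\mf c)$.
\begin{itemize}
\item[(1)] Each $P(\bd)$ has finite length. The multiplicity $[P(\bd):L(\bd')]$ is the value at $1$ of Nakajima's Kazhdan--Lusztig type polynomial of type $D_n$ for the pair $(\Phi_nP(\bd),\Phi_nL(\bd'))$, for any large $n$.
\item[(2)] For $n\ge\ell+6$, the irreducible oscillator representations of $U_q(C_n^{(1)})$ of level $\ell$ are indexed by the multisets $\bd$ of total level $\ell$. The character of each is a finite integer combination of the characters attached to the $P(\bd')$, with coefficients obtained by inverting the matrix in (1).
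\end{itemize}
\end{cor}
\pf The formula in (1) follows from Theorem \ref{thm:B}(3) and \cite{Na01,Na04}.

For finiteness, use the monomials $Y_{i,a}$ and $A_{i,a}$ of the theory of $q$-characters of $D_n^{(1)}$ \cite{FM}. Define a homomorphism $\eta$ from the group of Laurent monomials to $\Z[\kk^\times]$ by
\[
\eta(Y_{n,a})=\eta(Y_{n-1,a})=\langle a\rangle,\qquad\eta(Y_{n-k,a})=\langle a\tq^{\,k-1}\rangle+\langle a\tq^{\,1-k}\rangle\quad(k\ge2).
\]
Since $A_{i,a}=Y_{i,a\tq}\,Y_{i,a\tq^{-1}}\prod_{j\sim i}Y_{j,a}^{-1}$, we have $\eta(A_{i,a})=0$ for all $i\ge2$.

Suppose that $L(\bd')$ is a composition factor of $P(\bd)$, and take $n$ such that all members of $\bd$ and $\bd'$ are visible. By \cite{FM}, the two highest monomials differ by a product of elements $A_{i,a}^{-1}$. Both highest weights have $m_1=0$, so $i=1$ does not occur. Hence the two monomials have the same image under $\eta$, and this image is a multiset of $\ell$ points.

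A dominant monomial with a given image is determined by a splitting of these $\ell$ points into signed singletons and ordered pairs. The number of splittings is bounded in terms of $\ell$ alone. Therefore only finitely many $\bd'$ can be reached from $\bd$ by repeatedly passing to composition factors. Each multiplicity is finite by Theorem \ref{thm:B}(3), so $P(\bd)$ has finite length.

The multiplicity matrix on this finite set is unitriangular with respect to highest weights. Part (2) now follows from Theorems \ref{thm:A}(1) and \ref{thm:B}(1), with $\e=(0^n)$.
\qed

{\small
\begin{thebibliography}{HKOTT}

\bibitem[AAY]{AAY} N. Andruskiewitsch, I. Angiono, H. Yamane, {\em On pointed Hopf superalgebras}, Contemp. Math. \textbf{544} (2011) 123--140.

\bibitem[BN]{BN} J. Beck, H. Nakajima, {\em Crystal bases and two-sided cells of quantum affine algebras}, Duke Math. J. \textbf{123} (2004) 335--402.

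\bibitem[BKK]{BKK} G. Benkart, S.-J. Kang, M. Kashiwara, {\em Crystal bases for the quantum superalgebra $U_q(\mathfrak{gl}(m,n))$}, J. Amer. Math. Soc. \textbf{13} (2000) 295--331.

\bibitem[CK]{CK} S. Cautis, J. Kamnitzer, {\em Quantum K-theoretic geometric Satake: the $SL_n$ case}, Compos. Math. \textbf{154} (2018) 275--327.

\bibitem[CKM]{CKM} S. Cautis, J. Kamnitzer, S. Morrison, {\em Webs and quantum skew Howe duality}, Math. Ann. \textbf{360} (2014) 351--390.

\bibitem[CP95]{CP95} V. Chari, A. Pressley, {\em Quantum affine algebras and their representations}, CMS Conf. Proc. \textbf{16} (1995) 59--78.

\bibitem[CP96]{CP96} V. Chari, A. Pressley, {\em Quantum affine algebras and affine Hecke algebras}, Pacific J. Math. \textbf{174} (1996) 295--326.

\bibitem[CP98]{CP98} V. Chari, A. Pressley, {\em Twisted quantum affine algebras}, Comm. Math. Phys. \textbf{196} (1998) 461--476.

\bibitem[CL]{CL} S.-J. Cheng, N. Lam, {\em Irreducible characters of general linear superalgebra and super duality}, Comm. Math. Phys. \textbf{298} (2010) 645--672.

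\bibitem[CLW]{CLW} S.-J. Cheng, N. Lam, W. Wang, {\em Super duality and irreducible characters of ortho-symplectic Lie superalgebras}, Invent. Math. \textbf{183} (2011) 189--224.

\bibitem[CT]{CT} D. Ciubotaru, P. Trapa, {\em Duality between $GL(n,\mathbb R)$, $GL(n,\mathbb Q_p)$, and the degenerate affine Hecke algebra for $\mathfrak{gl}(n)$}, Amer. J. Math. \textbf{134} (2012) 141--170.

\bibitem[DD]{DD} K. De Commer, J. R. Dzokou Talla, {\em Quantum $SL(2,\mathbb R)$ and its irreducible representations}, J. Operator Theory \textbf{91} (2024).

\bibitem[FM]{FM} E. Frenkel, E. Mukhin, {\em Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Comm. Math. Phys. \textbf{216} (2001) 23--57.

\bibitem[HKOTT]{HKOTT} G. Hatayama, A. Kuniba, M. Okado, T. Takagi, Z. Tsuboi, {\em Paths, crystals and fermionic formulae}, in MathPhys Odyssey 2001, Birkh\"auser, 2002, 205--272.

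\bibitem[He]{He} I. Heckenberger, {\em Lusztig isomorphisms for Drinfel'd doubles of bosonizations of Nichols algebras of diagonal type}, J. Algebra \textbf{323} (2010) 2130--2182.

\bibitem[Her]{Her} D. Hernandez, {\em Kirillov--Reshetikhin conjecture: the general case}, Int. Math. Res. Not. (2010) 149--193.

\bibitem[Ho]{Ho} R. Howe, {\em Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond}, Israel Math. Conf. Proc. \textbf{8} (1995) 1--182.

\bibitem[Ka]{Ka} M. Kashiwara, {\em On level-zero representations of quantized affine algebras}, Duke Math. J. \textbf{112} (2002) 117--175.

\bibitem[KMPY]{KMPY} M. Kashiwara, T. Miwa, J.-U. H. Petersen, C. M. Yung, {\em Perfect crystals and $q$-deformed Fock spaces}, Selecta Math. \textbf{2} (1996) 415--499.

\bibitem[KN]{KN} S. Khoroshkin, M. Nazarov, {\em Yangians and Mickelsson algebras I}, Transform. Groups \textbf{11} (2006) 625--658.

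\bibitem[KL]{KL20} J.-H. Kwon, S.-M. Lee, {\em Super duality for quantum affine algebras of type $A$}, Int. Math. Res. Not. (2022) 18446--18525.

\bibitem[KLO24]{KLO24} J.-H. Kwon, S.-M. Lee, M. Okado, {\em Oscillator representations of quantum affine orthosymplectic superalgebras}, Comm. Math. Phys. \textbf{405} (2024) 101.

\bibitem[KLO26]{KLO26} J.-H. Kwon, S.-M. Lee, M. Okado, {\em Oscillator representations of quantum affine orthosymplectic superalgebras II}, preprint (2026), arXiv:2610.28249.

\bibitem[KY]{KY} J.-H. Kwon, J. Yu, {\em $R$-matrix for generalized quantum groups of type $A$}, J. Algebra \textbf{566} (2021) 309--341.

\bibitem[Na01]{Na01} H. Nakajima, {\em Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001) 145--238.

\bibitem[Na04]{Na04} H. Nakajima, {\em Quiver varieties and $t$-analogs of $q$-characters of quantum affine algebras}, Ann. of Math. \textbf{160} (2004) 1057--1097.

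\bibitem[No]{No} M. Noumi, {\em Macdonald's symmetric polynomials as zonal spherical functions on some quantum homogeneous spaces}, Adv. Math. \textbf{123} (1996) 16--77.

\bibitem[Os]{Os} V. Ostrik, {\em Module categories, weak Hopf algebras and modular invariants}, Transform. Groups \textbf{8} (2003) 177--206.

\bibitem[SSS]{SSS} H. Salmasian, A. Savage, Y. Shen, {\em The disoriented skein and iquantum Brauer categories}, preprint (2025), arXiv:2507.12328.

\bibitem[ST]{ST} A. Sartori, D. Tubbenhauer, {\em Webs and $q$-Howe dualities in types BCD}, Trans. Amer. Math. Soc. \textbf{371} (2019) 7387--7431.

\bibitem[Ta]{Ta} M. Takeuchi, {\em Relative Hopf modules---equivalences and freeness criteria}, J. Algebra \textbf{60} (1979) 452--471.

\bibitem[TVW]{TVW} D. Tubbenhauer, P. Vaz, P. Wedrich, {\em Super $q$-Howe duality and web categories}, Algebr. Geom. Topol. \textbf{17} (2017) 3703--3749.

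\bibitem[We]{We} H. Wenzl, {\em Dualities for spin representations}, preprint (2020), arXiv:2005.11299.

\bibitem[Ya]{Ya} H. Yamane, {\em Quantized enveloping algebras associated with simple Lie superalgebras and their universal $R$-matrices}, Publ. Res. Inst. Math. Sci. \textbf{30} (1994) 15--87.

\end{thebibliography}}
\end{document}
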